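\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Mor}{\operatorname{Mor}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\rat}{\mathrm{rat}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
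\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title{Algebraic hyperbolicity of very general hyperplane sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A \subset \PP^N$ be any complex projective variety of dimension $n$. We prove that a very general hyperplane section of $A$ and its complement are algebraically hyperbolic away from the curves of $A$ that span a linear space of dimension $O(n^{3/2})$. The same holds for zero loci of sections of globally generated vector bundles. No group action is needed, and the linear system need not be complete or be a multiple of another one. For threefolds that are not swept out by curves of small span, we obtain a necessary and sufficient condition for the very general hyperplane section to be algebraically hyperbolic.
\end{abstract}

\maketitle

\section{Introduction}
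Let $X$ be a complex projective variety with an ample divisor $H$. Following Demailly \cite{Demailly}, we call $X$ {\em algebraically hyperbolic} if, for some $\epsilon>0$, the bound
$$2g(C)-2 \geq \epsilon \deg_H(C)$$
holds for all integral curves $C \subset X$, where $g(C)$ is the geometric genus. If it holds for all curves not contained in a subset $\Sigma$, we say that $X$ is algebraically hyperbolic {\em modulo} $\Sigma$. Haase and Ilten \cite{HaaseIlten} and Coskun and Riedl \cite{CR} studied which linear systems on a threefold with a dense group orbit have an algebraically hyperbolic very general member. In this paper, we consider the question for every linear system on every projective variety. We show that hyperbolicity can only fail along curves that impose few conditions on the linear system.

For hypersurfaces and complete intersections in $\PP^n$, the answer is known. It rests on the work of Clemens \cite{Clemens}, Ein \cite{Ein, Ein2} and Voisin \cite{Voisin}, and was finished in \cite{CRquintic, Yeong, LouZhao, Seo}. Complements are treated in \cite{Chen, PacienzaRousseau}, and \cite{GHX1} contains recent results on the Kobayashi hyperbolicity of both. The method of \cite{CR} has been applied to homogeneous, toric and spherical varieties \cite{Mioranci, MoragaYeong, KwonSeo}. On an arbitrary variety, there are results for multiples of a fixed divisor \cite{Ein2, CLR, Brotbek}. To our knowledge, all criteria that apply to uniruled varieties use that the equations can be written in terms of products of sections of smaller line bundles. Our criterion involves only the projective geometry of the embedding.

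\begin{theorem}\label{thm-hyperplane}
Let $A \subset \PP^N$ be a projective variety of dimension $n \geq 2$, with arbitrary singularities. Let $\Sigma$ be the union of the curves in $A$ whose span has dimension at most $2n-2$ and the rational curves in $A$ whose span has dimension at most $42(n+1)\sqrt{n}$. There exists $\epsilon>0$ such that a very general hyperplane section $X$ has the following properties.
\begin{enumerate}
\item Every curve $C \subset X$ not contained in $\Sigma$ satisfies $2g(C)-2 \geq \epsilon \deg C$.
\item Every subvariety of $X$ not contained in $\Sigma$ is of general type.
\item Every curve $C \subset A$ not contained in $X \cup \Sigma$ satisfies $2g(C)-2+i_X(C) \geq \epsilon \deg C$, where $i_X(C)$ is the number of points over $X$ on the normalization of $C$.
\end{enumerate}
\end{theorem}

For example, $\Sigma$ is empty if the linear system separates sufficiently many points, or jets of sufficiently high order, where both bounds are $O(n^{3/2})$. The theorem also applies to sparse polynomials and to toric hypersurfaces of any dimension (see \S \ref{sec-examples}). For threefolds, we obtain a more precise result. By the {\em sectional genus} of a surface, we mean the geometric genus of its general hyperplane section.

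\begin{theorem}\label{thm-threefold}
Let $A \subset \PP^N$ be a threefold. Assume that a very general point of $A$ lies on no curve spanning at most a $\PP^3$ and on no rational curve spanning at most a $\PP^7$. Then a very general hyperplane section $X$ is algebraically hyperbolic modulo the union of the curves in $A$ spanning at most a $\PP^3$. Moreover, $X$ is algebraically hyperbolic if and only if $A$ contains no surface of sectional genus $0$ or $1$.
\end{theorem}

We do not expect these bounds to be optimal, and they do not recover the sharp degree ranges in \cite{CR} or in $\PP^n$. Since hypersurfaces of degree $2n-3$ in $\PP^n$ contain lines, the bound on the span in Theorem \ref{thm-hyperplane} has to grow at least linearly with $n$. We do not know whether a linear bound suffices. In Theorem \ref{thm-threefold}, $\PP^7$ cannot be replaced by $\PP^4$ (see Example \ref{ex-determinantal}).

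Theorem \ref{thm-hyperplane} is a special case of a result on vector bundles. Let $\cE$ be a vector bundle on $A$ generated by a subspace $V \subset H^0(A,\cE)$. A curve $\Gamma \subset A$ {\em imposes $s$ conditions} if the restriction map $V \to H^0(\Gamma, \cE|_\Gamma)$ has rank $s$. Let $\Sigma_k$ be the union of the curves that impose at most $k$ conditions, and let $\Sigma_k^{\rat}$ be the union of those that are rational. When $V$ is the space of linear forms, a curve imposes $s$ conditions exactly when it spans a $\PP^{s-1}$.

\begin{theorem}\label{thm-main}
Let $A \subset \PP^N$ be a projective variety of dimension $n$ with hyperplane class $H$. Let $\cE$ be a vector bundle of rank $r<n$ generated by $V \subset H^0(A,\cE)$. There exists $\epsilon>0$ with the following property. Let $X$ be the zero locus of a very general $F \in V$, and let $W \to A$ be a resolution of a subvariety of dimension $w \geq 1$. Assume that we are in one of two cases.
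\begin{enumerate}
\item[(I)] $W$ maps into $X$. Set $D=0$ and $m=n-r$.
\item[(II)] $r=1$, $W$ does not map into $X$, and the reduced preimage $D$ of $X$ has simple normal crossings. Set $m=n$.
\end{enumerate}
Let $k=\lfloor 42(n+1)\sqrt{m} \rfloor$. If $W$ does not map into $\Sigma_{2n-1} \cup \Sigma_k^{\rat}$, then
$$\vol(K_W+D) \geq \epsilon^w\, H^w \cdot W .$$
\end{theorem}

The proof begins with the variational method of Clemens, Ein and Voisin. A curve on $X$ deforms with $X$, so its normal sheaf is generically a quotient of the Lazarsfeld-Mukai bundle $M$ of $V$. The usual next step is to bound the degrees of the quotients of $M$ from below by a small negative multiple of the degree of the curve. There is no such bound in our generality (see Example \ref{ex-determinantal}). Instead, we use a very negative quotient to produce rational curves.

As in \cite{CRquintic, CR}, a quotient of $M$ corresponds to a scroll containing the curve. If the genus is small, then after reducing modulo $p$ and composing with Frobenius, the curve deforms together with its scroll. The optimal bend-and-break of Jovinelly, Lehmann and Riedl \cite{JLR} then breaks off a rational curve on a scroll of small degree, and such a curve has small span. The main point is to choose a scroll that has small dimension and many deformations compared to its degree. We find it in the Harder-Narasimhan filtration of $M$ by an extremal argument.

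\subsection*{The organization of the paper} In \S \ref{sec-preliminaries}, we study curves imposing few conditions, prove a relative form of bend-and-break and describe our setup. In \S \ref{sec-genus}, we establish the basic inequality and prove the three theorems. In \S \ref{sec-examples}, we give applications and discuss the limits of the results.

\section{Preliminaries}\label{sec-preliminaries}
In this section, we collect the tools for the proofs. Varieties and curves are integral, and we work over $\CC$ except in the proof of Lemma \ref{lem-bb}. We keep the notation $A \subset \PP^N$, $H$, $\cE$, $V$ of Theorem \ref{thm-main}, and define $M$ by
$$0 \to M \to V \otimes \OO_A \to \cE \to 0.$$

The {\em slopes} of a vector bundle on a smooth projective curve are its Harder-Narasimhan slopes, each repeated according to rank. A subsheaf of rank $\rho$ has degree at most the sum of the $\rho$ largest slopes. The slopes of a tensor product are the pairwise sums of the slopes of the factors \cite{HL}. We call a bundle {\em negative} if it is zero or all its slopes are negative. A nonzero bundle is negative if and only if its dual is ample.

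\subsection{Curves imposing few conditions} For $r \leq j \leq \dim V$, let $G_j \to A$ be the Grassmann bundle of pairs $(x,U)$, where $U \subset M_x$ has codimension $j$ in $V$. Let $\gamma$ be the projection from $G_j$ to the Grassmannian of $V$, and let $\xi$ be the pullback of the Pl\"ucker class. The class $\xi$ is nef. A map from a smooth projective curve $C$ to $G_j$ consists of a map $f: C \to A$ and a subbundle $U \subset f^*M$ of corank $j$ in $V \otimes \OO_C$. We have $\xi \cdot C=-\deg U$.

\begin{lemma}\label{lem-conditions}
\begin{enumerate}
\item The set $\Sigma_j$ is closed. There is $\epsilon_j>0$ such that $\xi \cdot C \geq \epsilon_j\, H \cdot C$ for every curve $C \to G_j$ whose image in $A$ is not contained in $\Sigma_j$.
\item If a map $\PP^1 \to G_j$ of $\xi$-degree $e$ projects onto a curve $\Gamma \subset A$, then $\Gamma$ imposes at most $e+j$ conditions.
\item The union $\Sigma^{\rat}_{k,b}$ of the rational curves of $H$-degree at most $b$ that impose at most $k$ conditions is closed.
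\end{enumerate}
\end{lemma}

\begin{proof}
The fiber of $\gamma$ over $U$ is the common zero locus of the sections in $U$. Hence, $\Sigma_j$ is the image in $A$ of the closed set of points of $G_j$ that are not isolated in their fibers. Away from this closed set, the first map in the Stein factorization of $\gamma$ is an isomorphism, so $\gamma^*\gamma_*\OO(-H) \to \OO(-H)$ is surjective there. Consequently, for large $a$, the base locus of $a\xi-H$ lies over $\Sigma_j$, and we may take $\epsilon_j=1/a$. This proves (1). For planes, the same argument appears in \cite{LouZhao} and \cite[Proposition 4.3]{Seo}.

In (2), the restriction of $V$ to $\PP^1$ factors through the sections of $(V \otimes \OO_{\PP^1})/U$. This bundle is globally generated of rank $j$ and degree $e$, so it has $e+j$ independent sections.

For (3), we may assume $k \leq \dim V$. Consider the pairs consisting of a subspace $U \subset V$ of codimension $k$ and a nonconstant genus $0$ stable map of degree at most $b$ into the common zero locus of $U$. They form a proper family, and the union of the images is $\Sigma^{\rat}_{k,b}$.
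\end{proof}

\subsection{Bend-and-break} We will apply bend-and-break on a variety $Z \to A$ whose dimension may be larger than that of $A$. We need rational curves that are not contracted in $A$. The next lemma is a relative version of the theorem of Miyaoka and Mori \cite{MM}, with the constant of \cite{JLR}. The step that breaks the curve at many points at once is \cite[Lemma 2.1]{JLR}; we include a proof.

\begin{lemma}\label{lem-bb}
Let $Z$ be a smooth projective variety and let $\pi: Z \to \PP^N$ be a morphism whose image has dimension $n$. Let $f: C \to Z$ be a map from a smooth projective curve, and set
$$\cK=\ker\left(f^*T_Z \to f^*\pi^*T_{\PP^N}\right).$$
Assume that $\cK$ has a negative subsheaf of finite colength $\ell$, and that $\Delta=-K_Z \cdot C-\ell$ is positive. Let $L$ be an ample $\QQ$-divisor on $Z$ and let $C^\circ \subset C$ be a nonempty open set. Then there is a map $R: \PP^1 \to Z$ such that $\pi \circ R$ is nonconstant, its image meets $\pi f(C^\circ)$, and
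$$L \cdot R \leq (n+1)\frac{L \cdot C}{\Delta}.$$
\end{lemma}

\begin{proof}
Spread the data out over a finitely generated subring of $\CC$. After localizing, the formation of $\cK$ commutes with base change, and the dual of the given subsheaf remains ample on every fiber. The pairs $(R,c)$, with $R$ as in the statement, $c \in C^\circ$ and $\pi R(0)=\pi f(c)$, form a scheme of finite type over this ring. Hence, it suffices to find $R$ over the algebraic closure of each finite residue field.

Let $g$ be the genus of $C$ and let $f_q: C_q \to Z$ be the composition of $f$ with the Frobenius map of large degree $q$. Every component of $\Mor(C_q,Z)$ through $f_q$ has dimension at least $-qK_Z \cdot C+(1-g)\dim Z$ \cite[II.1]{Kollar}. Set
$$b=\left\lfloor \frac{q\Delta+(1-g)\dim Z}{n+1} \right\rfloor$$
and choose distinct points $c_1,\dots,c_b \in C_q$ over $C^\circ$. Put $x_i=\pi f_q(c_i)$. Let $\cB$ be a component through $f_q$ of the locus of maps $\phi$ with $\pi\phi(c_i)=x_i$ for all $i$. These conditions lower the dimension by at most $nb$. The tangent space at $f_q$ to the fiber of $\Mor(C_q,Z) \to \Mor(C_q,\PP^N)$ is the space of sections of the Frobenius pullback of $\cK$. The pullback of the negative subsheaf has no sections, so this space has dimension at most $q\ell$. Therefore, the image of $\cB$ in $\Mor(C_q,\PP^N)$ has dimension at least
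$$q\Delta+(1-g)\dim Z-nb \geq b.$$

Regard a map to $\PP^N$ as a rank one subsheaf of $\OO_{C_q}^{N+1}$. Let $\cQ$ be the closure of the image of $\cB$ in the Quot scheme of such subsheaves. The universal subsheaf $\cS$ is a line bundle on $C_q \times \cQ$, and $\cS^\vee$ comes with $N+1$ sections. We claim that $\cS^\vee$ has positive degree on $\{c\} \times \Gamma$ for every complete curve $\Gamma \subset \cQ$. This degree is independent of $c$. It is nonnegative, because for general $c$ the sections do not all vanish on $\{c\} \times \Gamma$. If it were zero, then on each $\{c\} \times \Gamma$ the sections would either all vanish identically, or be proportional and have no common zero. The subsheaves parameterized by $\Gamma$ would then have the same saturation and agree with it outside a fixed finite set. There are only finitely many such subsheaves of a given degree, which proves the claim.

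On $\{c_i\} \times \cQ$, the map $\cS \to \OO^{N+1}$ factors through the line corresponding to $x_i$. Its vanishing is therefore the vanishing of a single section of $\cS^\vee|_{\{c_i\} \times \cQ}$. By the claim and the inequality $\dim \cQ \geq b$, these $b$ sections have a common zero. Choose a smooth pointed curve $(S,0)$ and a map $S \setminus \{0\} \to \cB$ whose limit in $\cQ$ is such a zero.

The $N+1$ sections have finitely many common zeros on the smooth surface $C_q \times S$, including the points $(c_i,0)$. Hence, the rational map $C_q \times S \dashrightarrow \PP^N$ is undefined at each $(c_i,0)$. Resolve the rational map $C_q \times S \dashrightarrow Z$ by blowing up points over $0$. The fiber over $(c_i,0)$ is a connected tree of rational curves. It is not contracted in $\PP^N$, and it meets the proper transform of $\{c_i\} \times S$, which maps to $x_i$. It thus has a component $R_i$ whose image in $\PP^N$ is a curve through $x_i$. Since $\sum_i L \cdot R_i \leq q\, L \cdot C$, one of the $R_i$ has degree at most $(q/b)\, L \cdot C$. Finally, $q/b$ tends to $(n+1)/\Delta$ and the possible degrees form a discrete set, so the required bound holds for large $q$.
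\end{proof}

\subsection{Setup}\label{sec-setup} Choose a countable algebraically closed field over which $A$, $\cE$ and $V$ are defined. We take $F$ outside all the proper closed subsets of $V$ defined over this field. Let $W \to A$ and $D$ be as in Case (I) or (II) of Theorem \ref{thm-main}, and let $P$ be a very ample divisor on $W$.

By the choice of $F$, these data spread out over a base that is smooth over $V$. Cutting the base down through the given point, we obtain an \'etale map $B \to V$ with $B$ irreducible, a polarized smooth projective family $\cY \to B$ with a relative normal crossings divisor $\cD$, and a morphism
$$x: \cY \to A.$$
One fiber is $(W,D,P)$, and $x$ is generically finite on every fiber. From now on, $F$ denotes the tautological section of $V \otimes \OO_\cY$, and $F(x)$ denotes its image in $x^*\cE$. In Case (I), $F(x)=0$ and $\cD=0$. In Case (II), the zero set of $F(x)$ is $\cD$. The closure $A'$ of $x(\cY)$ contains the image of $W$. Let $n' \leq n$ be its dimension.

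Let $C$ be a very general complete intersection curve, cut out by large multiples of the polarization, in a very general fiber of $\cY \to B$. If $w=1$, then $C$ is the fiber itself. The curve $C$ avoids any given subset of codimension two in $\cY$ and is not contained in any given countable union of proper closed subsets. In particular, the finitely many torsion-free sheaves that we consider are locally free near $C$, our rational maps are defined near $C$, and kernels commute with restriction to $C$. The degree and the slopes of a sheaf on $\cY$ will always be those of its restriction to $C$. Set
$$\Theta=T_\cY(-\log \cD), \qquad \chi=-\deg \Theta, \qquad h=x^*H \cdot C.$$
Up to a common positive factor, $\chi$ and $h$ are $(K_W+D) \cdot P^{w-1}$ and $H \cdot P^{w-1}$. Our goal is to bound $\chi/h$ from below.

Let $T$ be the {\em vertical tangent sheaf}, the kernel of $\Theta \to x^*T_{\PP^N}$. It is closed under the Lie bracket. We write $M$ for $x^*M$ and define
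$$M^+=M+\OO_\cY \cdot F \subset V \otimes \OO_\cY.$$
Thus, $M^+=M$ in Case (I) and $M^+ \cong M \oplus \OO_\cY$ in Case (II). For a vector field $v$ on $\cY$, let $\nabla_v$ denote the componentwise derivative on $V \otimes \OO_\cY$.

\begin{lemma}\label{lem-vertical}
For every local section $v$ of $T$, the operator $\nabla_v$ preserves $M$ and $M^+$. The map $v \mapsto \nabla_vF$ embeds $T$ in $M^+$. Its corank $c_0$ is $n'-w-r$ in Case (I) and $n'-w$ in Case (II). In particular, $c_0 \leq m-1$.
\end{lemma}

\begin{proof}
The bundle $M$ is locally generated by sections pulled back from $A$, and $\nabla_v$ kills these sections. Hence, $\nabla_v$ preserves $M$. In Case (II), trivialize $\cE$ locally on $A$. Since $v$ is tangent to $\cD$, we have $v(F(x))=aF(x)$ for a regular function $a$. Since $v$ is vertical, $v(F(x))=(\nabla_vF)(x)$. Thus, $\nabla_vF-aF$ lies in $M$, and $\nabla_v$ preserves $M^+$.

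If $\nabla_vF=0$, then $v$ is tangent to the fibers of $\cY \to B$. As $x$ is generically finite on these fibers, $v=0$. Finally, $T$ has rank $\dim V+w-n'$, while $M^+$ has rank $\dim V-r$ in Case (I) and $\dim V$ in Case (II).
\end{proof}

We identify $T$ with its image in $M^+$.

\begin{definition}
Let $U \subset M^+$ be a saturated subsheaf. Let $T_U$ be the kernel of the $\OO_\cY$-linear map
$$T \to \sHom(U,M^+/U), \qquad v \mapsto (u \mapsto \nabla_v u).$$
Let $j_U$ be the corank of $U \cap M$ in $V \otimes \OO_\cY$, and set
$$\delta_U=-\deg T_U, \qquad e_U=-\deg (U \cap M).$$
\end{definition}

The sheaf $U \cap M$ is saturated in $V \otimes \OO_\cY$, so it defines a map $C \to G_{j_U}$ of $\xi$-degree $e_U$. By Lemma \ref{lem-conditions} (1),
\begin{equation}\label{eq-eps}
e_U \geq \epsilon_{j_U} h \quad \mbox{if } A' \not\subset \Sigma_{j_U}.
\end{equation}

\section{Bounding the genus}\label{sec-genus}
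In this section, we bound $\chi$ in terms of a subsheaf $U$ and then choose $U$ to make the bound effective. We keep the notation of \S \ref{sec-setup}.

\subsection{The basic inequality}

\begin{proposition}\label{prop-key}
Let $U \subset M^+$ be a saturated subsheaf such that $T/T_U$ is negative. Let $k \geq j_U$ be an integer such that $A' \not\subset \Sigma_k^{\rat}$. Then
$$\chi \geq \delta_U-\frac{n'+1}{k+1-j_U}\, e_U .$$
\end{proposition}

\begin{proof}
We may assume that $\delta_U>\chi$. Sending a general point $y \in \cY$ to $\big((x(y),U_y \cap M_y),\,U_y\big)$ defines a rational map from $\cY$ to the product of $G_{j_U}$ with a Grassmannian of $V$. Let $Z$ be a resolution of the closure of the image, and let $\pi: Z \to A' \subset \PP^N$ be the projection. The dominant rational map $\cY \dashrightarrow Z$ restricts to a morphism $f: C \to Z$.

If $v \in T$ and $\nabla_v$ preserves $U$, then it also preserves $U \cap M$. Hence, the differential $\Theta|_C \to f^*T_Z$ has kernel $T_U|_C$. By generic smoothness, its cokernel has finite length $\ell'$, and
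$$-K_Z \cdot C=-\chi+\delta_U+\ell'.$$
Let $\cK$ be as in Lemma \ref{lem-bb}. The intersection of $\cK$ with the image of $\Theta|_C$ is the negative bundle $(T/T_U)|_C$. Its colength $\ell$ in $\cK$ is therefore at most $\ell'$. Thus, Lemma \ref{lem-bb} applies with $\Delta \geq \delta_U-\chi>0$.

Fix an ample divisor $\Lambda$ on $Z$ and a rational number $\eta>0$, and set $L=\xi+\eta\Lambda$. The curves of $L$-degree at most $(n'+1)L \cdot C/\Delta$ have $H$-degree bounded by some $b$. By Lemma \ref{lem-conditions} (3) and the choice of $C$, the points of $C$ that do not map to $\Sigma^{\rat}_{k,b}$ form a nonempty open set $C^\circ$. Let $R$ be the rational curve given by Lemma \ref{lem-bb}. Its image in $A$ has degree at most $b$ and is not contained in $\Sigma^{\rat}_{k,b}$, so it imposes at least $k+1$ conditions. By Lemma \ref{lem-conditions} (2),
$$k+1-j_U \leq \xi \cdot R \leq L \cdot R \leq (n'+1)\,\frac{e_U+\eta\, \Lambda \cdot C}{\delta_U-\chi}.$$
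Letting $\eta$ tend to $0$ proves the proposition.
\end{proof}

\subsection{Choosing the subsheaf} To use Proposition \ref{prop-key}, we need a subsheaf for which both $j_U$ and $e_U/\delta_U$ are bounded in terms of the dimension. We start with a numerical lemma.

\begin{lemma}\label{lem-numerical}
Let $\lambda_1 \geq \lambda_2 \geq \cdots \geq 0$ be a sequence that is eventually zero, let $\delta \geq 0$ and let $m$ be a positive integer. Assume the following.
\begin{enumerate}
\item $\sum_{i \geq m} \lambda_i \leq \delta$.
\item Whenever $\lambda_i>\lambda_{i+1}$, there is a set of at least $i/2$ pairs $(\alpha,\beta)$ with $\alpha \leq i<\beta$ over which the sum of the differences $\lambda_\alpha-\lambda_\beta$ is at most $\delta$.
\end{enumerate}
Then $\sum_i \lambda_i \leq 40\sqrt{m}\,\delta$.
\end{lemma}

\begin{proof}
Set $d_i=\lambda_i-\lambda_{i+1}$, so that $\sum \lambda_i=\sum i\,d_i$. Call $i$ a jump if $d_i>0$. For $t \geq 1$, let $I_t$ be the set of the $4t$ integers $i$ with $2t(t-1)<i \leq 2t(t+1)$.

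Let $i \in I_t$ be a jump. There are at most $t(t-1)/2<i/4$ pairs with $\alpha \leq i<\beta$ and $\beta-\alpha<t$. Hence, more than $i/4$ of the pairs in (2) have $\beta-\alpha \geq t$, and one of them has $\lambda_\alpha-\lambda_\beta \leq 4\delta/i$. In other words, $i$ lies in an interval $J_i=[\alpha,\beta-1]$ of at least $t$ integers such that
$$\sum_{l \in J_i} d_l \leq \frac{4\delta}{i}.$$

Divide $I_t$ into four blocks of $t$ consecutive integers, and let $[a,b]$ be one of them. Note that $b/a \leq 5/4$. For each jump $i$ in the block, $J_i$ contains $a$ or $b$. Let $i'$ be the largest jump in the block with $a \in J_{i'}$, and let $i''$ be the smallest with $b \in J_{i''}$, when they exist. Every jump in the block lies in $[a,i']$ or in $[i'',b]$. The first interval contributes at most $4\delta$ to $\sum i\,d_i$, and the second at most $4\delta\, b/a \leq 5\delta$. Thus, each $I_t$ contributes at most $36\delta$.

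Let $t_0=\lfloor \sqrt m \rfloor$. Since $m \leq t_0^2+2t_0$, every $i>2t_0(t_0+1)$ is at least $4m/3$, and so satisfies $i \leq 4(i-m+1)$. These indices contribute at most
$$4\sum_{i \geq m}(i-m+1)\,d_i=4\sum_{i \geq m}\lambda_i \leq 4\delta.$$
The total is at most $(36t_0+4)\delta \leq 40\sqrt m\,\delta$.
\end{proof}

The next argument compares the gaps in a Harder-Narasimhan filtration with the variation of the filtration. This idea comes from the Grauert-M\"ulich theorem (see \cite{HL}, and \cite{LRT} for families of curves).

\begin{proposition}\label{prop-choice}
There is a saturated subsheaf $U \subset M^+$ such that $T/T_U$ is negative,
$$j_U \leq r+2(m-1) \quad \mbox{and} \quad e_U \leq 40\sqrt m\,\delta_U.$$
\end{proposition}

\begin{proof}
Let $0 \subsetneq U_1 \subsetneq \dots \subsetneq U_s=M^+$ be the filtration by saturated subsheaves that induces the Harder-Narasimhan filtration on the general fiber of $\cY \to B$. By the Mehta-Ramanathan theorem \cite{HL}, it also induces the Harder-Narasimhan filtration on $C$. The sheaf $M^+$ is contained in a trivial bundle and has the nonzero section $F$. Hence, $U_1$ has slope $0$ and contains $F$.

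Let $U$ be any of the sheaves $U_1,\dots,U_s$. Then $T/T_U$ is negative, since it embeds in $\sHom(U,M^+/U)$. Define
$$i(U)=\rk(M^+/U), \qquad \rho(U)=\rk(T/T_U).$$
Because $F$ is a section of $U$, we have $U=(U \cap M)+\OO_\cY \cdot F$. It follows that $j_U=r+i(U)$ and $e_U=-\deg U$. For the same reason, $\nabla_vF$ lies in $U$ for every $v \in T_U$, that is, $T_U \subset U$. The corank of this inclusion is
$$c(U)=c_0+\rho(U)-i(U) \geq 0.$$

Now choose $U$ among the $U_l$ so that $i(U)-2\rho(U)$ is maximal. This quantity is zero for $M^+$, so $\rho(U) \leq i(U)/2$ and $0 \leq c(U) \leq c_0-i(U)/2$. By Lemma \ref{lem-vertical},
$$i(U) \leq 2(m-1) \quad \mbox{and} \quad c(U) \leq m-1.$$
This gives the bound on $j_U$. Let $\lambda_1 \geq \lambda_2 \geq \cdots \geq 0$ be the slopes of $U^\vee$, followed by zeros. Their sum is $e_U$, so it remains to check the hypotheses of Lemma \ref{lem-numerical} with $\delta=\delta_U$.

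Since $T_U$ has corank $c(U)$ in $U$, we have $\delta_U \geq \sum_{i>c(U)}\lambda_i$. This implies (1). For (2), suppose that $\lambda_i>\lambda_{i+1}$, and let $U' \subset U$ be the term of the filtration with corank $i$ in $U$. Let $Q$ be the image of the map
$$T_U \to \sHom(U',U/U')$$
given by $\nabla$. The kernel is $T_U \cap T_{U'}$, so the maximality of $U$ gives
$$\rk Q \geq \rho(U')-\rho(U) \geq i/2.$$
The kernel has nonpositive degree because it is contained in a trivial bundle. Therefore, $\deg Q \geq -\delta_U$. On the other hand, the slopes of $\sHom(U',U/U')$ are the numbers $\lambda_\beta-\lambda_\alpha$ with $\alpha \leq i<\beta \leq \rk U$, and $\deg Q$ is at most the sum of $\rk Q$ of them. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
We may assume that $\dim V \geq 2n$, since otherwise $\Sigma_{2n-1}=A$. The variety $A'$ contains the image of $W$, so it lies in neither $\Sigma_{2n-1}$ nor $\Sigma_k^{\rat}$. Let $U$ be given by Proposition \ref{prop-choice}. In both cases, $j_U \leq 2n-1$, and hence
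$$k+1-j_U \geq 40(n+1)\sqrt m+3.$$
By Proposition \ref{prop-key},
$$\chi \geq \left(\frac{1}{40\sqrt m}-\frac{n+1}{40(n+1)\sqrt m+3}\right)e_U.$$
The coefficient is positive. By (\ref{eq-eps}), $\chi \geq \epsilon h$ for some $\epsilon>0$ depending only on $A$, $H$, $\cE$ and $V$. We have shown that
\begin{equation}\label{eq-nef}
(K_W+D) \cdot P^{w-1} \geq \epsilon\, H \cdot P^{w-1}
\end{equation}
for every very ample divisor $P$, and therefore for every nef $\QQ$-divisor $P$, on every resolution $W$ allowed by the theorem. This finishes the proof if $w=1$.

In general, let $\Lambda$ be an ample divisor on $W$. Let $t>0$ be a rational number such that $L_t=K_W+D+t\Lambda$ is big. The divisor $L_t$ is $\QQ$-linearly equivalent to the log canonical divisor of a klt pair. By \cite{BCHM}, this pair has a log terminal model $W \dashrightarrow W_t$, which is a birational contraction. Let $\mu: W' \to W$ be a common resolution on which $D'=\mu^{-1}(D)_{\mathrm{red}}$ has simple normal crossings. Then $\mu^*L_t=P+E$, where $P$ is the pullback of a nef $\QQ$-divisor on $W_t$, $E$ is exceptional over $W_t$, and $P^w=\vol(L_t)$. Every $\mu$-exceptional divisor is exceptional over $W_t$, and all divisors exceptional over $W_t$ have intersection zero with $P^{w-1}$. Applying (\ref{eq-nef}) on $W'$ and then the Hodge inequality, we obtain
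$$P^w=(K_{W'}+D'+t\mu^*\Lambda) \cdot P^{w-1} \geq \epsilon\, H \cdot P^{w-1} \geq \epsilon\,(H^w \cdot W)^{1/w}\,(P^w)^{(w-1)/w}.$$
Hence, $\vol(L_t) \geq \epsilon^w\, H^w \cdot W$ for every rational $t>0$ for which $L_t$ is big. The volume is continuous in $t$ and positive for large $t$, so the same bound holds for all $t \geq 0$.
\end{proof}

Theorem \ref{thm-hyperplane} follows by taking $\cE=\OO_A(1)$ and letting $V$ be the space of linear forms.

\subsection{The case of threefolds} When $A$ is a threefold, $T$ has corank at most one in $M$. We can then use the second fundamental form in place of the Harder-Narasimhan filtration.

\begin{proof}[Proof of Theorem \ref{thm-threefold}]
Let $\cE=\OO_A(1)$ and let $V$ be the space of linear forms. By assumption, $A$ is contained in neither $\Sigma_4$ nor $\Sigma_8^{\rat}$. Let $W$ be the normalization of a curve on $X$ that is not contained in $\Sigma_4$. We are in Case (I), with $\chi=2g(W)-2$ and $\deg M=-h$. Set $\delta=-\deg T$. By Lemma \ref{lem-vertical}, $n'$ is $2$ or $3$.

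If $n'=2$, then $T$ has full rank in $M$, so $\delta \geq h$. Proposition \ref{prop-key} with $U=M$ and $k=4$ gives $\chi \geq \delta-3h/4 \geq h/4$.

Suppose that $n'=3$. Proposition \ref{prop-key} with $U=M$ and $k=8$ gives
\begin{equation}\label{eq-half}
\chi \geq \delta-h/2.
\end{equation}
Let $\cN$ be the quotient of $M$ by the saturation of $T$. It has rank one. Set $\nu=-\deg \cN$, so that $h \leq \delta+\nu$. If $\nu \leq 0$, then $\chi \geq h/2$ by (\ref{eq-half}). We may therefore assume that $\nu>0$.

For sections $u,v$ of $T$, we have $\nabla_uv-\nabla_vu=[u,v]$. Hence, $(u,v) \mapsto \nabla_uv$ induces a symmetric bilinear form $T \otimes T \to \cN$. Let $\rho$ be its rank, let $T_0 \subset T$ be its kernel, and let $U$ be the saturation of $T_0$ in $M$. Then $j_U=\rho+2$. The form embeds $T/T_0$ in $(T/T_0)^\vee \otimes \cN$, so $\deg(T/T_0) \leq -\rho\nu/2$. Consequently,
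\begin{equation}\label{eq-rank}
0 \leq e_U \leq -\deg T_0 \leq \delta-\rho\nu/2.
\end{equation}
We distinguish three cases.

\textbf{Case 1:} $\rho \geq 3$. By (\ref{eq-rank}), $\nu \leq 2\delta/3$, so $\delta \geq 3h/5$. By (\ref{eq-half}), $\chi \geq h/10$.

\textbf{Case 2:} $\rho=2$. By (\ref{eq-half}), (\ref{eq-rank}) and (\ref{eq-eps}),
$$\chi \geq (\delta-\nu)/2 \geq e_U/2 \geq \epsilon_4h/2.$$

\textbf{Case 3:} $\rho \leq 1$. We first check that $T_0 \subset T_U$. This is the classical linearity of the fibers of the Gauss map \cite{GriffithsHarris}. We work at the generic point of $\cY$. Let $u,v \in T_0$ and $z \in T$. Then $\nabla_uv$ and $\nabla_zv$ lie in $T$, and so does
$$\nabla_z\nabla_uv=\nabla_u\nabla_zv+\nabla_{[z,u]}v.$$
Thus, $\nabla_uv \in T_0$, as required.

Since $\rho \leq 1$, the sheaf $T_U$ is $T_0$ or $T$. In either case, $T/T_U$ is negative and $\delta_U \geq e_U$ by (\ref{eq-rank}). As $j_U \leq 3$, Proposition \ref{prop-key} with $k=8$ and (\ref{eq-eps}) give
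$$\chi \geq e_U-\tfrac{4}{6}\,e_U \geq \epsilon_{j_U}h/3.$$

We conclude that $X$ is algebraically hyperbolic modulo $\Sigma_4$. By Lemma \ref{lem-conditions} (1), $\Sigma_4$ is a proper closed subset of $A$. The curves in $X \cap \Sigma_4$ are the hyperplane sections of its finitely many two-dimensional components. If $A$ contains no surface of sectional genus at most $1$, then these curves have genus at least $2$, and $X$ is algebraically hyperbolic. Conversely, a surface of sectional genus at most $1$ meets $X$ in a curve of geometric genus at most $1$.
\end{proof}

\begin{remark}
Guo, Hou and Xie \cite[Theorem 1.1]{GHX2} have recently announced that every entire curve on a smooth projective surface of general type lies in a rational or elliptic curve. By the classification of surfaces, a smooth algebraically hyperbolic surface is of general type. Granting their result, if $A$ is smooth, then the condition in Theorem \ref{thm-threefold} is also equivalent to the Kobayashi hyperbolicity of $X$.
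\end{remark}

\section{Examples}\label{sec-examples}
In this section, we apply Theorem \ref{thm-main} to several kinds of linear systems. We assume that $n \geq 2$ and set $k_n=\lfloor 42(n+1)\sqrt n \rfloor$. The exceptional set in Theorem \ref{thm-main} is always contained in the closed set $\Sigma_{k_n}$.

\subsection{Linear systems that separate points or jets}

\begin{corollary}
Let $V \subset H^0(A,L)$ be a base-point-free linear system on a projective variety of dimension $n$, and let $A^\circ \subset A$ be open. Assume that $V$ separates any $k_n+1$ distinct points of $A^\circ$, or that it generates $k_n$-jets at every point of $A^\circ$. Then a very general member $X$ is algebraically hyperbolic modulo $A \setminus A^\circ$, and every subvariety of $X$ that meets $A^\circ$ is of general type.
\end{corollary}

\begin{proof}
A curve that meets $A^\circ$ contains $k_n+1$ distinct points of $A^\circ$. It also meets the $k_n$th infinitesimal neighborhood of each of its points in a scheme of length at least $k_n+1$. Under either hypothesis, it imposes more than $k_n$ conditions. Hence, $\Sigma_{k_n}$ is disjoint from $A^\circ$.
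\end{proof}

For a vector bundle of rank $r$, a set of $s$ separated points imposes $rs$ conditions. Thus, if $m=n-r \leq r$, a very general zero locus is algebraically hyperbolic once $V$ separates more than $126\sqrt m$ points. This bound does not depend on $A$ or on its dimension.

\subsection{Sparse polynomials} Any affine hypersurface can be made hyperbolic by adding a bounded number of terms in one variable each. The exponents of these terms are arbitrary.

\begin{corollary}
Let $G \in \CC[x_1,\dots,x_n]$ be any polynomial. For each $i$, let $d_{i1},\dots,d_{ik_n}$ be distinct positive integers. For very general coefficients $a_0$ and $a_{ij}$, every subvariety of the hypersurface
$$G(x_1,\dots,x_n)+a_0+\sum_{i=1}^n\sum_{j=1}^{k_n}a_{ij}\,x_i^{d_{ij}}=0$$
in $\CC^n$ is birational to a smooth projective variety of general type.
\end{corollary}

\begin{proof}
Let $V$ be spanned by $G$, $1$ and the monomials $x_i^{d_{ij}}$. Choose a projective compactification $A$ of $\CC^n$ on which $V$ extends to a base-point-free linear system. On any curve in $\CC^n$, some $x_i$ is nonconstant, so $1,x_i^{d_{i1}},\dots,x_i^{d_{ik_n}}$ are linearly independent there. Hence, $\Sigma_{k_n}$ is disjoint from $\CC^n$. Apply Theorem \ref{thm-main} and rescale the equation so that $G$ has coefficient $1$.
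\end{proof}

\subsection{A very general hypersurface in a toric variety} Let $\Pi \subset \mathbb{R}^n$ be a lattice polytope of dimension $n$. Let $A$ be the associated projective toric variety, and let $V$ be spanned by the monomials in $\Pi$. The {\em lattice width} of $\Pi$ is the least length of its image under a nonzero integral linear form. We make no assumption on the singularities of $A$ or on the Minkowski summands of $\Pi$.

\begin{corollary}
There is a constant $w_n$, depending only on $n$, with the following property. If $\Pi$ has lattice width at least $w_n$, then a very general member $X$ of $V$ is algebraically hyperbolic modulo the toric boundary, and every subvariety of $X$ that meets the torus is of general type.
\end{corollary}

\begin{proof}
By the generalized flatness theorem \cite{AHN}, a convex body of sufficiently large lattice width contains the image of any given bounded set under an affine automorphism of $\ZZ^n$. We may thus assume that $\Pi$ contains $k_n$ times the standard simplex. Then $V$ contains $1,x_i,\dots,x_i^{k_n}$ for every $i$. As before, $\Sigma_{k_n}$ is disjoint from the torus.
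\end{proof}

\subsection{Determinantal surfaces} We end with an example that shows what cannot be improved.

\begin{example}\label{ex-determinantal}
Let $\sigma_1,\sigma_2$ be general forms of degree $a \geq 5$ on $\PP^3$. Let $A \subset \PP^3 \times \PP^1$ be the threefold $\sigma_1y_2=\sigma_2y_1$, embedded by $\OO(b,1)$. It is the blowup of $\PP^3$ along the curve $\sigma_1=\sigma_2=0$. A general hyperplane section has equation $q_1y_1+q_2y_2=0$, where $q_1,q_2$ have degree $b$. It contains the smooth curve $C=\{q_1=q_2=0\}$. These curves sweep out $A$, and
$$2g(C)-2=b^2(2b-4), \qquad \deg C=b^2(a+b), \qquad \deg N_{C/X}=-ab^2.$$

Suppose first that $b \geq k_3$. Every curve outside the exceptional divisor imposes at least $b+1$ conditions, so Theorem \ref{thm-main} applies to $C$. As $a$ grows, the genus stays fixed and $\deg N_{C/X}/\deg C$ tends to $-1$. Hence, $\epsilon$ cannot be chosen to depend only on $n$. Moreover, the trivial bound $\deg N_{C/X} \geq -\deg C$ is asymptotically sharp, however large the spans of the curves through a general point are.

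Now let $b=2$, so that $C$ is elliptic. We claim that every curve through a very general point of $A$ imposes at least $6$ conditions. If its image in $\PP^3$ is not a line or a conic, it already imposes $6$ conditions on quadrics. A conic imposes $5$ conditions on quadrics. It imposes more on $V$ unless $\sigma_1/\sigma_2$ is constant on it, and this does not happen because the general member of the pencil is not uniruled. Finally, a line through a general point is not a trisecant of the base curve. Hence, $\sigma_1/\sigma_2$ has degree at least $a-2 \geq 3$ on it, and the line imposes $6$ conditions. Thus, all curves through a very general point of $A$ span at least a $\PP^5$, yet the elliptic curves on the hyperplane sections sweep out $A$. This shows that Theorem \ref{thm-threefold} fails if $\PP^7$ is replaced by $\PP^4$.
\end{example}

We do not know whether Theorem \ref{thm-threefold} holds with $\PP^5$ or $\PP^6$ in place of $\PP^7$.

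\end{document}
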